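\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\dbar{\bar{\partial}}
\newcommand\bF{\mathbf{F}}
\newcommand\bU{\mathbf{U}}
\newcommand\bt{\mathbf{t}}
\newcommand\Sym{\mathrm{Sym}}
\begin{document}
\title[Degree multiplication and stable uniqueness]
{Degree multiplication and stable uniqueness of braid monodromies and
Lefschetz pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic 4-manifold, and let $L$ be a
line bundle with $c_1(L)=[\omega]$. For large $k$, approximately holomorphic
sections of $L^k$ define a Lefschetz pencil on $X$ \cite{D} and a branched
covering $X\to\CP^2$ \cite{A1,AK1}. Both are canonical up to isotopy, and their
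monodromies determine $(X,\omega)$. Auroux and Katzarkov \cite{AK2} found a
formula which passes from the canonical monodromy in degree $k$ to that in
degree $2k$, again for large $k$. For pencils, Smith \cite{S} had shown that
this passage is universal.

The restriction to canonical monodromies of large degree is a serious one.
Every factorization of the appropriate shape defines a symplectic manifold
\cite{AK1,G}, but it need not be one of the canonical invariants of that
manifold. A single manifold can even carry infinitely many inequivalent pencils
with the same fiber class \cite{LS}. Auroux and Katzarkov therefore asked
\cite[\S 1.2]{AK2} whether every covering or pencil becomes canonical after
repeated doubling, and whether this leads to a combinatorial classification of
integral symplectic 4-manifolds. In the same spirit, Gompf
\cite[Conjecture 1.5 and the discussion after it]{G} proposed that there should
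be stabilization maps $\sigma_m$ on pencils, with
$\sigma_m\sigma_{m'}=\sigma_{mm'}$, such that two pencils define proportional
symplectic structures exactly when they have a common stabilization.

In this paper we extend the doubling formula to other multipliers $m$, and we
prove that, starting from an \emph{arbitrary} factorization, it produces the
canonical invariant for all large $m$. This answers the questions of Auroux and
Katzarkov, and gives the classification proposed by Gompf for Lefschetz pencils
on 4-manifolds.

\subsection{Monodromy invariants}

Fix $g\ge0$ and $n\ge1$, and put $d=2g-2+2n$. A \emph{monodromy datum} of type
$(g,n)$ is an object of one of the following two kinds.

(i) A factorization of the product of the boundary twists, in the mapping class
group $M_{g,n}$ of a surface of genus $g$ with $n$ boundary components, into
positive Dehn twists along curves which are non-zero in the homology of that
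surface. Equivalence is generated by Hurwitz moves and global conjugations,
which may permute the boundary components.

(ii) A factorization of the full twist in the braid group $B_d$ into powers of
half-twists with exponents $1$, $\pm2$, $3$, together with a compatible
geometric monodromy representation $\theta$ onto $S_n$. Equivalence is the
m-equivalence of \cite[\S1.1]{AK2}: Hurwitz moves, global conjugations, and
admissible creations and cancellations of pairs of nodes. After a conjugation
we may assume that $\theta$ has a fixed standard form.

A datum $\bF$ determines a \emph{total space} $(X,\omega,L)$. The number $g$ is
the genus of the pencil, $n$ is the number of base points or the degree of the
covering, and $c_1(L)=[\omega]$ is dual to a fiber. We write
$\bF_k(X,\omega,L)$ for the canonical datum of degree $k$, of whichever kind is
being discussed. This sequence is well defined up to equivalence and up to
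changing finitely many terms.

\subsection{The degree multiplication process}

Our main result applies to both kinds of data.

\begin{theo}\label{th:main}
Let $m\ge2$ and $mn>2g$. There are a homomorphism $\iota$, induced by an
inclusion of surfaces, and a word $\bU^m_{g,n}$, both depending only on
$(g,n,m)$, with the following properties. If $\bF$ is any monodromy datum of
type $(g,n)$, with total space $(X,\omega,L)$, then
\begin{equation}\label{eq:main}
\bF^{(m)}=\iota(\bF)\cdot\bU^m_{g,n}
\end{equation}
is a datum with total space $(X,m\omega,L^m)$, whose equivalence class depends
only on that of $\bF$. Moreover:

$(1)$ $(\bF^{(m)})^{(m')}\sim\bF^{(mm')}$ for every $m'\ge2$, and for $m=2$
formula \eqref{eq:main} is equivalent to the doubling formula of \cite{AK2};

$(2)$ $\bF^{(m)}\sim\bF_m(X,\omega,L)$ for all sufficiently large $m$.
\end{theo}

For coverings, the new representation $\theta$ also depends only on $(g,n,m)$.
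By adjunction, the new type is given by $n'=m^2n$ and $d'=md+3m(m-1)n$. This
implies $n'>g'$, so the left side of $(1)$ is defined. The inequality $n>g$
also holds for canonical data of large degree, so for them every $m\ge2$ is
permitted.

The word $\bU^m_{g,n}$ is the monodromy, away from the vertex, of a generic
algebraic map of degree $m$ on the cone over a curve. This description grows
out of the linear contraction used in \cite{AK2}.

The main point is $(2)$. Let $s=(s_0,s_1)$ or $(s_0,s_1,s_2)$ be the sections
defining the given map, and let $t_k$ be approximately holomorphic. We study
\[
s_0^{k-1}s+t_k .
\]
Where $|s_0|>1$ this defines almost the same map as $s$, and where $|s_0|<1$
almost the same map as $t_k$. By changing the metric on $L$ we sweep the
hypersurface $|s_0|=1$ across $X$, and so pass from the $k$-th multiple of $s$
to the canonical map. Donaldson's estimates fail near this hypersurface. We
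deal with this by deforming $s$ during the sweep so that it is always
holomorphic near the hypersurface. The errors there are then smaller than every
power of $k$, and a random perturbation gives enough transversality.
Approximately holomorphic sections have been combined with a prescribed pencil
before, for other purposes, in \cite{ADK,AMP}.

\subsection{Stable classification}

\begin{coro}\label{co:class}
Two data $\bF,\bF'$ of the same kind have symplectomorphic total spaces, up to
a positive constant factor, if and only if $\bF^{(m)}\sim\bF'^{(m')}$ for some
$m,m'$. Thus closed connected integral symplectic 4-manifolds up to scale
correspond bijectively to monodromy data up to equivalence and degree
multiplication.
\end{coro}

\begin{coro}\label{co:double}
$(1)$ For any datum with $n\ge2$ and total space $(X,\omega,L)$, the $j$-th
iterate of the doubling formula of \cite{AK2} gives $\bF_{2^j}(X,\omega,L)$
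for all large $j$.

$(2)$ Suppose that $(X,k_0\omega,L^{k_0})$ is the total space of a datum. Then
the canonical invariants of $(X,\omega,L)$ satisfy $\bF_{mk}\sim\bF_k^{(m)}$
for all large multiples $k$ of $k_0$, simultaneously for all $m\ge2$.
\end{coro}

\noindent{\bf Remark.} Doubling alone does not give the bijection of
Corollary \ref{co:class}, so the two reformulations of the question in
\cite[\S1.2]{AK2} need this amendment. Pencils of lines and of cubics on
$\CP^2$ never acquire the same number of base points by doubling. Even if
$\omega$ is fixed, odd torsion is an obstruction. On a Godeaux surface with a
line bundle $T$ of order five, take $L=K_X^a$ and $L'=K_X^a\otimes T$ with $a$
large. The symplectic forms are isotopic. After $j$ doublings, however, only
the first fiber class is dual to $2^jac_1(K_X)$.
\medskip

\noindent{\bf Remark.} The threshold in Theorem \ref{th:main}(2) depends on
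$\bF$, and we do not estimate it. We do not write out $\bU^m_{g,n}$ in
generators, beyond what \cite{AK2} gives for powers of two. The conjecture of
\cite[\S3.6]{AK2} on avoiding node cancellations is not addressed.
\medskip

Section 2 sets up the maps that we use. Formula \eqref{eq:main} and part $(1)$
of the theorem are proved in Section 3. Part $(2)$ and the corollaries are
proved in Section 4.

\section{Generic maps}

\subsection{Pencils and coverings}\label{ss:generic}

We treat pencils ($r=1$) and coverings ($r=2$) together. Conditions in square
brackets apply only when $r=2$. For $u=(u_0,\dots,u_r)$ put $z=u_1/u_0$ and
$w=u_2/u_0$; near $z=\infty$ exchange the roles of $u_0$ and $u_1$. A 3-jet of
a holomorphic map $u:\C^2\to\C^{r+1}$ is \emph{good} if one of the following
holds:

(a) $u_0=u_1=0$ and $du_0\wedge du_1\ne0$ [and $u_2\ne0$];

(b) $(u_0,u_1)\ne0$ and $z$ has a non-degenerate critical point [and $dw$ is
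non-zero on both branches of the fiber];

(c) $(u_0,u_1)\ne0$ and $dz\ne0$ [and, in local coordinates $(z,x)$, one of
$w_x$, $w_{xx}$, $w_{xxx}w_{xz}$ is non-zero].

The remaining jets form a closed algebraic set $\Sigma$ of complex codimension
three. It is invariant under changes of coordinates and under multiplication
of $u$ by a non-vanishing function.

\begin{defi}
Let $s=(s_0,\dots,s_r)$ be sections of a line bundle $L$ over a closed
connected oriented 4-manifold $X$, and let $B=\{s_0=s_1=0\}$. A positively
oriented almost-complex structure $J$ is \emph{adapted} to $s$ if:

$(1)$ $z:X-B\to\CP^1$ is $J$-holomorphic;

$(2)$ near $B$ and the critical points of $z$, the structure $J$ is integrable,
and $s$ is holomorphic and good in a suitable trivialization;

$(3)$ $[$the function $w$ is holomorphic along the fibers of $z$, and the common
zeros of its fiberwise derivatives $w_x,w_{xx}$, called cusp points, are
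transverse and positive$]$.

We call $s$ a \emph{generic map} if it has an adapted structure, $B$ is not
empty, and no vanishing cycle is null-homologous in a fiber minus $B$. An
\emph{isotopy} is a path of generic maps with adapted structures.
\end{defi}

The sections $s_0,s_1$ and the holomorphic frames near $B$ give local frames of
$L$ with $J$-holomorphic transition functions. We say that $s$ is
\emph{holomorphic} on an open set if $J$ is integrable there and all the $s_i$
are holomorphic in these frames. A fiber is \emph{regular} if it contains no
critical point and no cusp point. We use the following known results.
\smallskip

(I) Monodromy identifies generic maps, up to isotopy and diffeomorphism, with
monodromy data up to equivalence. See \cite{BH} for pencils and
\cite{AK1,KK} for coverings. For $r=2$ the branch curve is locally braided in
the sense of \cite[\S2.2]{AK2}, and is perturbed slightly before its monodromy
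is read off.

(II) A generic map has a symplectic form in the class $c_1(L)$ which tames any
given adapted structure. The isotopy class of this form depends only on the
isotopy class of the pencil \cite[Theorem 1.1]{G}. This is the form on the
total space. For coverings it agrees with the form of \cite{AK1}, which is
positive on the fibers and tames $J$ near the base points and critical points.

(III) Give $L$ a unitary connection with curvature $-2\pi i\omega$. Choose a
compatible almost-complex structure, with metric $\mathsf g$, and measure
derivatives with $k\mathsf g$. For large $k$ there are sections $t_k$ of
$\C^{r+1}\otimes L^k$ such that, for every $i$,
\begin{equation}\label{eq:ah}
|\nabla^it_k|=O(1),\qquad |\nabla^i\dbar t_k|=O(k^{-1/2}),\qquad
\mathrm{dist}(j^3t_k,\Sigma)\ge c>0 .
\end{equation}
Here $j^3$ denotes the holomorphic part of the jet. For a path of forms,
connections and compatible structures, the $t_k$ can be chosen to vary
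continuously, with uniform constants. This is \cite[Theorems 1.1 and 3.2]{A2},
applied to a Whitney stratification of $\Sigma$. The canonical pencils and
coverings are obtained from such sections by the small correction recalled
below, and any two sequences give isotopic maps for large $k$ \cite{D,A1,AK1}.

\subsection{Correcting almost generic sections}

We need the correction procedure of \cite{D,A1,AK1} with constants that vary
over $X$. Let $\ell$ and $A$ be large absolute constants. A \emph{chart}
consists of coordinates identifying an open set with the unit ball of $\C^2$,
together with a trivialization of the line bundle. It has \emph{quality}
$\gamma<1/A$ for a pair $(u,J)$ if, on the closed ball,
\[
\|u\|_{C^\ell}<\gamma^{-1},\qquad
\|J-i\|_{C^\ell}+\|\dbar u\|_{C^\ell}<\gamma^A,\qquad
\mathrm{dist}(j^3u,\Sigma)>\gamma .
\]
An \emph{atlas} over a compact set $K$ is a finite family of charts, with
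assigned qualities, whose half-size balls cover $K$. Whenever charts of
qualities $\gamma,\gamma'$ meet, we require that $\gamma'\ge\gamma^2$ and that
the changes of coordinates and trivialization be bounded by $\gamma^{-1}$ in
$C^{\ell+1}$.

\begin{lemma}\label{l:correct}
Suppose that $(u,J)$ has an atlas over $K$, that $J$ is adapted to $u$ outside
$K$, and that $u$ and the charts are holomorphic near $\partial K$. Then
$(u,J)$ can be modified inside $K$, by less than $\gamma$ in the $C^4$ norm of
each chart, so that $J$ becomes adapted to $u$. The isotopy class of the result
does not depend on the choices in the construction. It is unchanged if charts
are added or if the data are deformed continuously.
\end{lemma}

\begin{proof}
Call a quantity \emph{controlled} if it lies between two powers of $\gamma$
whose exponents do not depend on $A$. Call it \emph{negligible} if it is at
most $\gamma^{cA}$ with $c>0$ absolute. These notions agree on overlapping
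charts. If an expression required to be non-zero in (a)--(c) were too small at
a point where it is relevant, a change of the jet smaller than $\gamma$ would
move it into $\Sigma$. Hence the implicit function theorem applies below with
controlled constants. Only a bounded number of derivatives is lost.

The zeros of $(u_0,u_1)$ and of $\partial z$ are non-degenerate and separated
by a controlled distance. In a chart around such a point, a fixed linear
solution operator for $\dbar$ gives a holomorphic map $u'$ negligibly close to
$u$. Using a cut-off, replace $(u,J)$ by $(u',i)$ on a ball of controlled
radius. Outside the corresponding half-size balls, $|\partial z|$ has a
controlled lower bound and $\dbar z$ is negligible. So a negligible change of
$J$, trivial where $\dbar z=0$, makes $z$ holomorphic. This finishes the case
$r=1$.

For $r=2$, let $R$ be the zero set of the fiberwise $(1,0)$-derivative of $w$.
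Outside the half-size balls, $z|_R$ is a local diffeomorphism except near the
isolated cusp points. Cover this part of $R$ by boxes of controlled size, in
coordinates $(z,x)$ with $x$ holomorphic along the fibers, such that $R$ stays
in the middle half of the $x$-discs. Use a single box near each cusp point.
Choose a partition of unity $\chi_\nu$ along $R$ whose members are functions of
$z$ in their boxes. The Cauchy integral gives negligible solutions of
$\dbar_xv_\nu=\dbar_xw$. Then $w-\sum\chi_\nu v_\nu$ is holomorphic along the
fibers in a neighborhood of $R$ of controlled radius, which contains its
fiberwise critical points. Cut off the correction outside this neighborhood.
Away from $R$ the fiberwise derivative of $w$ has a controlled lower bound, so
a negligible change of the complex structure of the fibers makes $w$
holomorphic on them. The cusp points remain transverse and positive.

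Nothing is changed near $\partial K$. Finally, the construction works with a
parameter and extends given choices at the end points. Indeed, two charts used
at the same point in the first step differ negligibly after a holomorphic
change of one of them. Their coordinates, trivializations and maps $u'$ can
therefore be interpolated linearly. The corrections of $w$ can also be
interpolated linearly, and the nearby choices of $J$ form a contractible set.
This proves the last assertions.
\end{proof}

\section{The degree multiplication formula}

\subsection{Linear systems near a fiber}\label{ss:systems}

Suppose that the generic map $s$ is holomorphic on a neighborhood $U$ of the
regular fiber $F=s_0^{-1}(0)$. Write $\Sym^m$ for the space of homogeneous
polynomials of degree $m$ in $s_0,\dots,s_r$. A \emph{system of degree $m$} is
a finite-dimensional space $W\supset\Sym^m$ of holomorphic sections of $L^m$
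over $U$ such that almost every $u\in W^{r+1}$ is good on $U$.

Choose neighborhoods $U_0\Subset U_1\Subset U$ of $F$, and a cut-off $\beta$
equal to $1$ on $U_0$ and supported in $U_1$. For $u\in W^{r+1}$ put
\[
\hat u=s_0^{m-1}s+\beta\,(u-s_0^{m-1}s).
\]
Outside $U_1$ this defines the same projective map as $s$. Call $u$
\emph{allowed} if $u/s_0^m$ is uniformly $\epsilon_0$-close to $s/s_0$ on a
neighborhood of the collar $\overline U_1-U_0$. We take $\epsilon_0$ so small
that $u$ is good on the collar and Lemma \ref{l:correct} applies there to
$\hat u$, in fixed holomorphic coordinates with the trivialization $s_0^m$.
This choice is independent of $m$ and $W$. For a good allowed $u$, let $[s,W]$
be the isotopy class of the correction of $\hat u$.

\begin{lemma}\label{l:system}
The class $[s,W]$ is independent of the choices. It is unchanged when $U$ is
shrunk, when $W$ is enlarged to another system, or when $(s,J,W)$ is deformed
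continuously. It is a class of generic maps, with symplectic form $m\omega$.
\end{lemma}

\begin{proof}
The allowed elements form a convex open set. The pairs $(p,u)$ with $p\in U_1$,
$u$ allowed and $j^3_pu\in\Sigma$ form an analytic set. Its projection to the
allowed set is proper, because $p$ cannot lie in the collar. By Remmert's
theorem the image is analytic. It has measure zero, so its complement is
connected, and the class is independent of $u$. Different collars and cut-offs
are compared by taking $u$ very close to $s_0^{m-1}s$. The assertions on $U$
and $W$ follow. Since being good and allowed is an open condition, the class is
locally constant under deformations.

For small $\epsilon_0$ the corrected almost-complex structure is close to $J$,
so it is tamed by $\omega$. Every component of a fiber thus has positive
$m\omega$-area, and hence contains a base point. So the map is generic, and
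(II) identifies its symplectic form.
\end{proof}

\subsection{Cones}\label{ss:cones}

Let $Y$ be the total space of the holomorphic line bundle $L|_F$. This is the
cone over $F$ with its vertex removed. Pull $L|_F$ and $s_1,\dots,s_r$ back to
$Y$, and let $s_0$ be the tautological section. These sections are good on
$Y$. For $r=2$ they define a covering branched along lines through
$(z,w)=(0,0)$. Put
\[
W_m=H^0(Y,L^m)=\bigoplus_{j=0}^m s_0^j\,H^0(F,L^{m-j}).
\]

A generic map is \emph{conical} if near $F$ it agrees with this holomorphic
model. Every generic map is isotopic to a conical one. To see this, make $F$
regular by a linear change of $(s_0,s_1)$, and trivialize the blown-up pencil
near $F$, using $s_1$ as the fiber coordinate near $B$ [in the trivialization
$s_2=1$]. Make the fiberwise complex structure [and $s_2/s_1$] independent of
$z$ by composing with a map of the base which collapses a small disc, and take
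the product almost-complex structure there. The same argument with a parameter
shows that isotopic conical maps are isotopic through conical maps.

We say that a space of sections \emph{immerses} a manifold if it has no base
points and defines an immersion into projective space.

\begin{lemma}\label{l:cone}
Let $m\ge2$. If $W\subset W_m$ contains $\Sym^m$ and a subspace of
$H^0(F,L^m)$ which immerses $F$, then $W$ is a system on $Y$.
\end{lemma}

\begin{proof}
The sections $s_0^m$ and $s_0s_i^{m-1}$ detect the direction of the rulings. So
$W$ generates 1-jets everywhere, except possibly at $B$ when $r=1$.

Let $r=1$. By Sard's theorem, almost every $u$ vanishes transversely, and
$d(u_1/u_0)$ and $d(u_0/u_1)$ vanish transversely outside $B$. At the finitely
many points of $B$, almost every $u$ has $u_0\neq0$ and $dz|_{TF}\ne0$.

Let $r=2$. Away from the ramification curve of $s$, the space $\Sym^m$
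generates 2-jets. Almost every $u$ therefore avoids there the degeneracies of
codimension three in its 2-jet, and is transverse to the locus $w_x=w_{xx}=0$.
This last condition says that $w_{xxx}w_{xz}\ne0$. Now fix $p$ on the
ramification curve. If $u$ is bad at $p$, then the $3\times3$ matrix $j^1_pu$
is singular. This defines an irreducible hypersurface in $W^3$. The
hypersurface contains the element $\lambda^{m-1}s$, which is good at $p$ if
$\lambda\in\Sym^1$ and $\lambda(p)\ne0$. So the elements bad at $p$ have
codimension at least two. Since $p$ varies in a curve, the lemma follows.
\end{proof}

If $mn>2g$, then $L^m|_F$ is very ample and non-special. For conical $s$ we
define
\[
s^{(m)}=[s,W_m].
\]
By Lemmas \ref{l:system} and \ref{l:cone}, we may use instead the subspace
$H^0(F,L^m)\oplus s_0\Sym^{m-1}$. This subspace has constant dimension and
varies continuously in any path of cones. Hence $s^{(m)}$ depends only on the
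isotopy class of $s$, and is defined for all generic maps with $mn>2g$.

\begin{prop}\label{p:hol}
Suppose that $mn>2g$ and that $s$ is holomorphic near the regular fiber $F$. If
a system $W$ of degree $m$ immerses $F$, then $[s,W]=s^{(m)}$.
\end{prop}

\begin{proof}
The deformation of $U$ to the normal cone of $F$ is a holomorphic family with
fiber $U$ over $a\ne0$ and fiber $Y$ over $a=0$. The sections
$(s_0/a,s_1,\dots,s_r)$ extend to $a=0$ as the conical model. Choose a basis of
$W$ compatible with the filtration by order of vanishing along $F$, and divide
each element by the corresponding power of $a$. The limits span a subspace of
$W_m$ of the same dimension. It contains $\Sym^m$ and $W|_F$, so it is a system
by Lemma \ref{l:cone}.

Fix a small $a_0>0$. For $0\le a\le a_0$ the fibers of the family are
$C^\infty$-close to each other on a fixed compact neighborhood of $F$ in $Y$.
We can thus replace this part of $(X,s_0/a_0,s_1,\dots,s_r)$ by the
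corresponding part of the fiber over $a$, patching near its boundary by Lemma
\ref{l:correct}. This deforms $(s,W)$ to a conical pair, and Lemma
\ref{l:system} applies.
\end{proof}

\begin{prop}\label{p:comp}
If $m,m'\ge2$ and $mn>2g$, then $(s^{(m)})^{(m')}=s^{(mm')}$.
\end{prop}

\begin{proof}
Take $s$ conical. Represent $s^{(m)}$ by a good $u\in W_m^{r+1}$ very close to
$s_0^{m-1}s$, such that $F'=u_0^{-1}(0)\cap U_0$ is a regular fiber. The space
$W_{mm'}$ immerses $Y$, because it contains $H^0(F,L^{mm'})$ and
$s_0H^0(F,L^{mm'-1})$. Near $F'$ it is a system of degree $m'$ for $u$. By
Proposition \ref{p:hol}, a good element $v\in W_{mm'}^{r+1}$ very close to
$u_0^{m'-1}u$ represents $(s^{(m)})^{(m')}$. But $v$ is also close to
$s_0^{mm'-1}s$, so it represents $s^{(mm')}$. The two patched maps agree near
$F'$. Elsewhere in $U_0$ both are arbitrarily close to the good map $u$, and on
the collar both are close to $s$. Linear interpolation and Lemma
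\ref{l:correct} give an isotopy.
\end{proof}

\subsection{The universal word}\label{ss:word}

Fix one cone $Y$ of type $(g,n)$ [with $d$ distinct branch lines and the
standard $\theta$]. Perform the construction of \S\ref{ss:systems} on $Y$
itself, using $W_m$. The resulting map $\tilde u$ agrees with the conical model
near the vertex. After a small generic perturbation, no other special point
lies over $z=0$ [and no other branch of the branch curve passes through the
origin].

A fiber of $\tilde u$ near $z=0$ contains a copy of $F$ with discs around $B$
removed. For coverings, a line $z=\mathrm{const}$ near the origin contains a
disc meeting just the $d$ branch lines. These inclusions define $\iota$. The
monodromy of $\tilde u$ around $z=0$ is the image under $\iota$ of the product
of the boundary twists, or of the full twist. We define $\bU^m_{g,n}$ to be the
word formed by the other factors.

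Now let $\bF$ be any datum of type $(g,n)$. Remove a small neighborhood of the
vertex, and insert the Lefschetz fibration over a small disc, or the branched
covering of a small bidisc, with monodromy $\bF$. This produces a conical
generic map $s$ with monodromy $\bF$. The same replacement turns $\tilde u$
into a representative of $s^{(m)}$. It changes the monodromy only by replacing
the factor at $z=0$ with $\iota(\bF)$. Thus $s^{(m)}$ has the monodromy
\eqref{eq:main}.

\subsection{The case $m=2$}

\begin{prop}\label{p:two}
If $n>g$, the monodromy of $s^{(2)}$ is given by the doubling formulas of
\cite[Theorems 3 and 4]{AK2}.
\end{prop}

\begin{proof}
We recall which map is studied in \cite{AK2}. The covering $f$ is contracted
until its branch curve consists of $d$ concurrent lines outside a small ball
around $(1:1:1)$; thus we may take $f$ conical. It is then composed with a
generic quadratic map $V$ close to the map which squares the homogeneous
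coordinates. The composite is good except at the finitely many points where
the two ramification curves meet. Near these points it is replaced by a good
holomorphic perturbation. Section 3 of \cite{AK2} computes the monodromy of the
result from that of $f$; the case $d>n(n-1)$ is covered by the remark after
Theorem 3 there. The size of $k$ is needed only to identify this map with a
canonical covering.

Take affine coordinates centered at $(1:1:1)$ and rescale the source and
target. Then $V$ is close to $(z,w)\mapsto(z+az^2,w+aw^2)$ with $a$ small. So
$V\circ f$ is given by an allowed element $u\in W_2^3$. Near each of its bad
points, the small holomorphic perturbations which are good form a connected
set, by the argument of Lemma \ref{l:system}. Hence the map of \cite{AK2} is
isotopic to the one given by a good element of $W_2^3$ close to $u$.

For a pencil, choose the cone so that $B$ is an unbranched fiber of a simple
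covering $(s_1:s_2):F\to\CP^1$. The first two components of $V(s_0,s_1,s_2)$
form a good allowed element of $W_2^2$. Its vanishing cycles away from the
vertex are the ones computed in \cite[\S4]{AK2}.
\end{proof}

This proves Theorem \ref{th:main} except for $(2)$. The construction of
\cite{AK2} just recalled also makes sense when $2\le n\le g$. The last
paragraph of the proof of Lemma \ref{l:system} shows that its total space is
still $(X,2\omega,L^2)$.

\section{Comparison with approximately holomorphic maps}

\subsection{Admissible paths}

Let $J$ be adapted to $s$. The local frames of \S\ref{ss:generic} give each
Hermitian metric on $L$ a Chern connection, defined by
$\nabla e=(\partial\log|e|^2)\,e$. We describe the metric by its \emph{weight}
$\varphi=-\log|s_0|^2$. Call it \emph{positive} if the form
$\frac{i}{2\pi}F_\nabla$ tames $J$. This is a convex condition on $\varphi$,
and by (II) the form is then the symplectic form of $s$.

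On a cone $Y$, fix $m_0$ with $(m_0-1)n>2g$. Then $W_j$ immerses $Y$ for all
$j\ge m_0$. Call a metric on $L$ \emph{Fubini--Study} if
$\sum|\lambda_i|^2=1$ for some basis $(\lambda_i)$ of $W_{m_0}$.

\begin{defi}
A smooth path $(s_\tau,J_\tau,\varphi_\tau)_{\tau\in[0,1]}$ of generic maps,
adapted structures and positive metrics is \emph{admissible} if:

$(1)$ the maps are holomorphic on a neighborhood of $\{\varphi_\tau=0\}$ in
$X\times[0,1]$;

$(2)$ for $\tau=0$, the map is conical and the metric is Fubini--Study on a
neighborhood of $\{\varphi_0\ge0\}$;

$(3)$ $\varphi_1>0$ everywhere.
\end{defi}

Theorem \ref{th:main}(2) follows from the next two propositions.

\begin{prop}\label{p:path}
Every isotopy class of generic maps contains an admissible path.
\end{prop}

\begin{prop}\label{p:compare}
If $s$ lies on an admissible path, then for all large $k$ the class $s^{(k)}$
is that of the canonical map of degree $k$.
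\end{prop}

\subsection{Proof of Proposition \ref{p:path}}

We first move a holomorphic annulus across the base of the pencil.

\begin{lemma}\label{l:sweep}
Every isotopy class contains a smooth path $(s(\rho),J_\rho)$,
$0\le\rho\le2$, with the following properties for some $\epsilon>0$ and some
neighborhood $\mathcal N$ of $B$. The map $s(\rho)$ is holomorphic on
$\mathcal N\cup\{||z|-\rho|<\epsilon\}$, and $s(2)$ is conical on
$\mathcal N\cup\{|z|\ge1\}$.
\end{lemma}

\begin{proof}
Start with a map which is conical near $B$ and near $\{|z|\ge1\}$, and whose
critical points and cusp points lie in distinct fibers. Using the local models
of these fibers, we may assume that it is holomorphic near disjoint closed
discs $D_i\subset\{|z|<1\}$ centered at their images. Blow up $B$, and put
$D=\{|z|\le3\}$ and $S=\bigcup D_i\cup\{1\le|z|\le3\}$. Along each exceptional
sphere over $D$ we have the fiber coordinate $x=s_0$, taken in a holomorphic
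trivialization near the base point [the one in which $x=1/w$].

The bundle $L$ has positive degree on every component of every fiber. So a
large power $L^a$ is very ample on all fibers and has no $H^1$ on them. Its
spaces of sections form a smooth vector bundle over $D$, holomorphic near $S$.
Extend this holomorphic structure over $D$ and choose a holomorphic frame. This
embeds the fibers in a projective space $\mathbb P$ [in
$\mathbb P\times\CP^1$, using $w$ as well].

Consider the Hilbert scheme of nodal curves $C$ in this space with
$H^1(C,\mathcal O_{\mathbb P}(1))=0$ [and with $w$ non-constant on each
component]. It is quasi-projective. It is also smooth, because
$H^1(C,T\mathbb P)=0$ and $T\mathbb P|_C$ maps generically onto the normal
bundle. Let $H_0$ parametrize such curves together with $n$ distinct smooth
points and a local coordinate centered at each. For $r=1$ each coordinate is
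specified by a pair of linear forms, of which it is the ratio. For $r=2$ the
points are the poles of $w$, required to be simple, and the coordinate is
$1/w$. Then $H_0$ is smooth and quasi-projective. By Jouanolou's lemma
\cite{J}, there is a bundle of affine spaces $H\to H_0$ whose total space is an
affine variety. Embed $H$ in a vector space. By the Docquier--Grauert theorem,
it is a holomorphic retract of a neighborhood.

Our family over $D$ is induced by a smooth map $\mu:D\to H$, holomorphic near
$S$, for which the marked coordinates agree with $x$ to first order. Indeed,
the linear forms can be normalized by affine conditions, so they and the lift
to $H$ are sections of affine bundles. We choose these holomorphically near
$S$ and extend them smoothly.

Fix $\rho\le5/4$. By Mergelyan's theorem, $\mu$ is uniformly approximated on
$\{|z|=\rho\}\cup\bigcup D_i$ by vector-valued rational functions with poles off
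this set. A cut-off gives a map uniformly close to $\mu$, holomorphic near this
set, and equal to $\mu$ for $|z|\ge3/2$. The same map serves for all nearby
values of $\rho$. For $\rho>5/4$ use $\mu$ itself. Combine finitely many of
these maps by a partition of unity \emph{in the variable $\rho$}, and retract
to $H$. We obtain a smooth family $\mu_\rho$, as close to $\mu$ in $C^0$ as we
wish. It is holomorphic on the $D_i$ and on $\{||z|-\rho|<\epsilon\}$ for some
$\epsilon<1/4$, and it equals $\mu$ if $|z|\ge3/2$ or $\rho\ge3/2$.

Replace the family over $D$ by the one induced by $\mu_\rho$. Over the $D_i$
this is a small holomorphic deformation, so the total space stays smooth and
the map stays good. Elsewhere the fibers stay smooth [and $w$ stays simply
ramified on them]. The total spaces form a smooth bundle over the interval of
$\rho$, so they can be identified with each other.

It remains to blow down. Let $x'$ be the marked coordinate given by
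$\mu_\rho$. Choose a cut-off $\chi(z,\rho)$ which vanishes where
$\mu_\rho\ne\mu$, equals $1$ for $|z|\ge5/2$ and for $\rho=2$, and depends only
on $\rho$ for $|z|\le9/4$. Then $x_\rho=\chi x+(1-\chi)x'$ is a fiberwise
holomorphic coordinate, and it is holomorphic over the annulus and the $D_i$.
Declare $(z,x_\rho)$ to be holomorphic near the exceptional spheres, and blow
them down. The complex structures now given near $B$, over the annulus and
over the $D_i$ agree on overlaps. They extend to adapted structures $J_\rho$,
with the original one at $\rho=2$, because the structures which make $z$
holomorphic and are prescribed on the fibers form an affine space.
\end{proof}

Next we construct the metrics, by the method of Thurston and Gompf \cite{G}.
On the blow-up, $L$ is ample on each fiber. A partition of unity in $(z,\rho)$
therefore gives metrics, with weights $\psi^\rho$, whose curvature is positive
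on $\ker dz$. By compactness of the unit tangent bundle, the weight
\[
(1-\eta)\log(1+|z|^2)+\eta\,\psi^\rho
\]
is positive on $X-B$ for all small $\eta>0$ and all $\rho$. If $e$ is a
holomorphic frame near a base point, then $-\log|e|^2$ is strictly
plurisubharmonic and tends to $-\infty$ at that point. Replace it by its
regularized maximum with $|\xi|^2-C$, where $\xi$ denotes local coordinates and
$C$ is large. This gives smooth positive metrics on $X$, with weights
\[
\varphi^\rho=\log(1+|z|^2)+O(\eta)\quad\text{outside }\mathcal N .
\]

For small $\eta$, the zero set of $\varphi^\rho-\log(1+\rho^2)$ lies in the
region where $s(\rho)$ is holomorphic. Letting $\rho$ decrease from $2$ to $0$
gives the middle part of our path. At $\rho=0$, add an increasing constant to
the weight. The zero set stays in $\mathcal N\cup\{|z|<\epsilon\}$, and
eventually the weight is positive everywhere. This gives the end of the path.

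We construct the beginning backwards from $\rho=2$. Let $\varphi$ be the weight
there, and let $\varphi_{FS}$ be a Fubini--Study weight on a conical
neighborhood $U$ of $F$. The difference $\varphi-\varphi_{FS}$ is bounded near
$F$, where both tend to $+\infty$. For large $C$, the regularized maximum of
$\varphi_{FS}$ and $\frac12\varphi+C$ equals the first function near $F$ and
the second near $\partial U$. It thus extends to a positive weight $\varphi'$
on $X$. Subtract an increasing constant $c$ from $\varphi$, and then
interpolate linearly from $\varphi-c$ to $\varphi'-c$. For large $c$ all the
zero sets lie in the conical region, and $\varphi'-c$ is Fubini--Study near the
set where it is non-negative. This proves Proposition \ref{p:path}.\qed

\subsection{Random sections}

Fix an admissible path. Choose $\delta>0$ so that $s_\tau$ is holomorphic near
$Z_\tau=\{|\varphi_\tau|\le4\delta\}$ for all $\tau$, condition $(2)$ holds near
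$\{\varphi_0\ge-4\delta\}$, and $\varphi_1>4\delta$. We often omit $\tau$ from
the notation. All constants are independent of $\tau$ and $k$.

Polar decomposition gives a structure $J'$ compatible with the curvature form.
It equals $J$ wherever $J$ is compatible, and in particular wherever $J$ is
integrable. Let $\mathsf g$ be its metric. By (III) there is a continuous path
$t_\tau$ of sections of $\C^{r+1}\otimes L^k$ satisfying \eqref{eq:ah} for
$J'$. Let $\beta$ be a function of $\varphi$ equal to $1$ for
$\varphi\ge-\delta$ and to $0$ for $\varphi\le-2\delta$. For a section $t$ put
\[
u(t)=s_0^{k-1}s+\beta t .
\]
We use $J'$ on $K=\{\varphi\ge-3\delta\}$ and $J$ outside $K$, where $u(t)$
defines the same map as $s$. Norms of sections are taken with respect to
$k\mathsf g$, over $\{\varphi\ge-4\delta\}$.

In this subsection $Z$ denotes $Z_\tau$ or, when $\tau=0$, possibly the larger
set $\{\varphi_0\ge-4\delta\}$.

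\begin{lemma}\label{l:dbar}
There is a section $t^\circ$ with
$\|t^\circ-t_\tau\|_{C^{\ell+1}}=O(k^{-1/2})$ and
$\|\dbar t^\circ\|_{C^\ell(Z)}=O(e^{-c\sqrt k})$.
\end{lemma}

\begin{proof}
We use a standard weighted estimate; compare \cite{De}. Choose finitely many
holomorphic coordinate balls, independent of $k$. Choose functions
$\beta_i,\chi_i$ compactly supported in them, with $\sum\beta_i=1$ near $Z$ and
$\chi_i=1$ near the support of $\beta_i$. On the $i$-th ball let $v_i$ be the
$L^2$-minimal solution of $\dbar v_i=\dbar(\beta_it_\tau)$. The right side and
its derivatives are $O(k^{-1/2})$.

For a point $p$ of the ball put $\psi=-\kappa(1+k|\xi-\xi(p)|^2)^{1/2}$. Its
first two derivatives are $O(\kappa)$ for $k\mathsf g$. The section
$e^\psi v_i$ is orthogonal to the holomorphic sections for the norm
$\int|\cdot|^2e^{-\psi}$. For small $\kappa$, H\"ormander's estimate gives
\[
\int|v_i|^2e^{\psi}\le C\int|\dbar v_i+v_i\dbar\psi|^2e^{\psi},
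\quad\text{hence}\quad
\int|v_i|^2e^{\psi}\le C'\int|\dbar v_i|^2e^{\psi}.
\]
By interior estimates on unit balls for $k\mathsf g$, the section $v_i$ and its
derivatives are $O(k^{-1/2})$ on the support of $\chi_i$, and
$O(e^{-c\sqrt k})$ on the support of $d\chi_i$. Put
$t^\circ=t_\tau-\sum\chi_iv_i$. Near $Z$ we have
$\dbar t^\circ=-\sum v_i\dbar\chi_i$.
\end{proof}

Fix a sufficiently large constant $C$. A \emph{random section on $Z$} is a sum
\[
\bt=t^\circ+\sum_\nu a_\nu\sigma_\nu
\]
with fewer than $Ck^2$ terms. The $a_\nu$ are independent and uniformly
distributed in the ball of radius $k^{-3}$ in $\C^{r+1}$. The section $t^\circ$
of $\C^{r+1}\otimes L^k$ and the sections $\sigma_\nu$ of $L^k$ must satisfy:

(i) their $C^{\ell+1}$ norms are less than $C$;

(ii) their $\dbar$-derivatives are less than $e^{-k^{1/4}}$ in $C^\ell(Z)$;

(iii) at each point of $Z$, the holomorphic 3-jets of some ten of the
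$\sigma_\nu$ have determinant of modulus greater than $k^{-C}$.

Note that $\|\bt-t^\circ\|_{C^{\ell+1}}=O(1/k)$. Suitable $\sigma_\nu$ exist.
For $p$ in a $k^{-1/2}$-net of $(Z,\mathsf g)$, take the sections
$\chi\,\xi^\alpha e^k$ with $|\alpha|\le3$. Here $\xi$ denotes holomorphic
coordinates centered at $p$, the holomorphic frame $e$ satisfies $|e(p)|=1$ and
$|e|\le\exp(-c|\xi|^2)$, and $\chi$ is a cut-off of fixed radius.

A \emph{small chart} at $p$ is such a coordinate ball of $\mathsf g$-radius
$1/k$, with the trivialization $\max(1,|s_0(p)|^k)\,e^k$. In a small chart
contained in $Z$, the section $u(\bt)$ is bounded in $C^\ell$, and
$\dbar u(\bt)=O(e^{-k^{1/4}})$ in $C^\ell$. For the second bound, note that
$|s_0|^k$ is exponentially large where $d\beta\ne0$.

\begin{lemma}\label{l:random}
There is a constant $N$ with the following property. Let $\bt,\bt'$ be
independent random sections on $Z$. With probability $1-O(1/k)$, every $t$ in
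the segment $[\bt,\bt']$ satisfies $\mathrm{dist}(j^3u(t),\Sigma)>k^{-N}$ in all
small charts contained in $Z$.
\end{lemma}

\begin{proof}
Transitions between overlapping small charts are bounded, so it suffices to
treat $O(k^4)$ charts. Suppose first that $|s_0(p)|^k\ge k^4$. In the chart at
$p$ we have $u(t)=f\cdot s/s_0+O(k^{-4})$, where $f$ is holomorphic and $f$,
$1/f$ are bounded in $C^\ell$. The jets of $s/s_0$ stay at a fixed distance
from $\Sigma$ before the coordinates are rescaled, and hence at distance at
least $ck^{-3}$ afterwards. The required bound then holds for all values of the
coefficients.

Suppose now that $|s_0(p)|^k<k^4$, so that $\beta=1$ on the chart. Fix a point
of the chart and $t=(1-\lambda)\bt+\lambda\bt'$. By symmetry assume
$\lambda\le\frac12$. Condition on all coefficients except the ten in $\bt$
supplied by (iii). The jet $j^3u(t)$ then has a probability density bounded by
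$k^{C_1}$, and it lies in a fixed bounded set. As $\Sigma$ is algebraic of real
codimension six, its $\gamma$-neighborhood in that set has volume
$O(\gamma^6)$. So the jet is within $2\gamma$ of $\Sigma$ with probability
$O(k^{C_1}\gamma^6)$.

The jet is uniformly Lipschitz in the point of the chart and in $\lambda$,
which together make five real variables. It is therefore enough to test
$O(\gamma^{-5})$ values per chart. The total probability of coming within
$\gamma$ of $\Sigma$ is $O(k^{C_1+4}\gamma)$. Any $N\ge C_1+6$ will do.
\end{proof}

\subsection{Proof of Proposition \ref{p:compare}}

Fix a large $k$. Let $\mathcal R_\tau$ be the set of random sections on
$Z_\tau$ with $\|t^\circ-t_\tau\|_{C^{\ell+1}}<k^{-1/4}$. It is non-empty by
Lemma \ref{l:dbar}.

We first describe an atlas over $K$. It is valid for every $u(t)$ on a segment
between two elements of $\mathcal R_\tau$ for which the conclusion of Lemma
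\ref{l:random} holds. Where $\varphi\le\delta$, use small charts, with quality
$k^{-N}$. Where $\varphi\ge\delta$, use the usual approximately holomorphic
charts of $\mathsf g$-radius $k^{-1/2}$, chosen holomorphic inside $Z_\tau$. In
these charts $s_0^{k-1}s$ is exponentially small, so by \eqref{eq:ah} the jets
of $u(t)$ stay at a fixed distance from $\Sigma$. The errors are $O(k^{-1/4})$,
and they are $O(e^{-k^{1/4}})$ inside $Z_\tau$. We can therefore assign a small
constant quality for $\varphi\ge3\delta$ and the quality $k^{-N}$ for
$\varphi\le2\delta$, interpolating $\log\gamma$ linearly in between. For large
$N$ the conditions on overlaps hold. Lemma \ref{l:correct} now assigns to
$u(t)$ an isotopy class, which is constant along the segment.
\smallskip

\emph{A class for each $\tau$.} Let $\bt\in\mathcal R_\tau$, and let $p_c$ be
the probability that the atlas is valid for $u(\bt)$ and gives the class $c$.
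Applying Lemma \ref{l:random} to two independent copies of $\bt$ gives
$\sum_cp_c^2>0.9$. So one class has $p_c>0.9$. Applying the lemma to two
different elements of $\mathcal R_\tau$ shows that this class does not depend
on $\bt$. Call it $c(\tau)$.
\smallskip

\emph{The class is constant.} The conditions defining $\mathcal R_\tau$ are
strict inequalities on compact sets. Hence a given $\bt\in\mathcal R_\tau$ lies
in $\mathcal R_{\tau'}$ for $\tau'$ close to $\tau$. Choose a compact set of
coefficients, of probability greater than $1/2$, on which $u(\bt)$ has the
class $c(\tau)$. By Lemma \ref{l:correct}, these coefficients give the same
class at all $\tau'$ close enough to $\tau$. Thus $c(\tau')=c(\tau)$, and so
$c(0)=c(1)$. It does not matter that the required closeness depends on $k$.
\smallskip

\emph{The end $\tau=1$.} Here $Z_1$ is empty and we can take $\bt=t_1$. The
section $u(t_1)$ is exponentially close to $t_1$. By (III), $c(1)$ is the class
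of the canonical map of degree $k$.
\smallskip

\emph{The end $\tau=0$.} Take $Z=\{\varphi_0\ge-4\delta\}$, which is contained
in the cone. By Lemma \ref{l:dbar}, we can choose $\bt\in\mathcal R_0$ to be a
random section on all of $Z$. Its errors are then smaller than every power of
$k$ throughout $K$. So we can lower all qualities to $k^{-N}$, add small charts
everywhere, and discard the other charts, without changing its class.

We construct a second random section $\bt'$ on $Z$, with $t^\circ=0$ and with
all $\sigma_\nu$ in $W_k$. Write $k=qm_0+j$ with $m_0\le j<2m_0$. For $p$ in a
$k^{-1/2}$-net of $Z$, make a unitary change of the basis $(\lambda_i)$ of
$W_{m_0}$ so that $|\lambda_0(p)|=1$ and the tangent plane of the immersion at
$p$ is the coordinate plane of $\lambda_1/\lambda_0$, $\lambda_2/\lambda_0$.
Choose $\kappa$ from a fixed basis of $W_j$ with $|\kappa(p)|\ge c$. Take the
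sections
\[
\kappa\,\lambda_0^{\,q-a-b}\lambda_1^a\lambda_2^b,\qquad a+b\le3 .
\]
They are holomorphic, and they are bounded near $Z$ because $|\lambda_i|\le1$.
This gives (i) and (ii). Within distance $k^{-1/2}$ of $p$ they are the
monomials of degree at most three in local coordinates, multiplied by a section
whose norm is bounded below. This gives (iii).

By Lemma \ref{l:random}, with positive probability $u(\bt')$ has the class
$c(0)$ and its jets avoid $\Sigma$. The section $s_0^{k-1}s+\bt'$ lies in
$W_k^{r+1}$. It is allowed for the collar
$\{-2\delta\le\varphi_0\le-\delta\}$, since $\bt'/s_0^k$ is exponentially small
there. Thus $u(\bt')$ is one of the sections $\hat u$ of \S\ref{ss:systems}.
The fixed charts used there can again be exchanged for small charts. Hence
$c(0)=s^{(k)}$, which proves Proposition \ref{p:compare} and Theorem
\ref{th:main}.\qed

\subsection{Proof of the corollaries}

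If $\bF^{(m)}\sim\bF'^{(m')}$, then $(X,m\omega)$ and $(X',m'\omega')$ are
symplectomorphic by Theorem \ref{th:main}. Conversely, suppose that the total
spaces are symplectomorphic up to a positive factor. The factor is rational,
and the torsion of $H^2(X;\mathbb Z)$ is finite. So there are positive integers
$a,a'$ such that $(X,a\omega,L^a)$ and $(X',a'\omega',L'^{a'})$ are isomorphic.
For large $k$, both $\bF^{(ak)}$ and $\bF'^{(a'k)}$ are equivalent to the
canonical datum of degree $k$ of this triple. By (III), every integral
symplectic 4-manifold occurs up to scale. This proves Corollary
\ref{co:class}. Since Proposition \ref{p:compare} concerns isotopy classes, the
same argument works on a fixed manifold, which is the setting of \cite{G}: two
generic maps have isotopic symplectic forms up to scale exactly when some
multiples of them are isotopic.

After $j$ doublings the type satisfies $n_j=4^jn$ and
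$2g_j-2=4^jn+2^j(2g-2-n)$. So $n_j>g_j$ from some index $j_0$ on. By the
observation after Proposition \ref{p:two}, the $j_0$-th double $\bF'$ has total
space $(X,2^{j_0}\omega,L^{2^{j_0}})$. By Theorem \ref{th:main}(1) its further
doubles are the data $\bF'^{(2^i)}$, and by Theorem \ref{th:main}(2) these are
eventually canonical. This proves Corollary \ref{co:double}(1).

Finally, let $\bF$ have total space $(X,k_0\omega,L^{k_0})$. Then
$\bF^{(j)}\sim\bF_{jk_0}$ for all $j$ beyond some threshold. For such $j$ and
every $m\ge2$ we get $\bF_{jk_0}^{(m)}\sim\bF^{(jm)}\sim\bF_{mjk_0}$, which is
Corollary \ref{co:double}(2).\qed

\end{document}
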